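\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\P{{\mathbb P}}
\def\w{\wedge}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Vogel cycles and the size of triangulations]
{Vogel cycles, the size of triangulations, and a real B\'ezout inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\R^n$ be a compact semialgebraic set described by $s$ polynomials
of degree at most $d$. Such a set can be triangulated with $(sd)^{2^{O(n)}}$
simplices, and it is a long-standing question whether a number singly
exponential in $n$ is enough. We show that it is not. The doubly exponential
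bound is sharp up to the constant in the top exponent, even for contractible
sets and for triangulations that are merely topological. Whitney
stratifications of complex quartic hypersurfaces, and the number of topological
types in a one-parameter family, can be doubly exponential as well. The main
tool is a product with a divisor, like the one by which Vogel cycles are built. The same
product gives a real B\'ezout inequality for the sum of all Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X\subset\R^n$ be a compact semialgebraic set, described by a Boolean
combination of equations and inequalities in $s$ polynomials of degree at most
$d$. By a theorem of {\L}ojasiewicz, \cite{L}, $X$ is homeomorphic to a finite
simplicial complex. The standard construction eliminates one variable at a time
and gives $(sd)^{2^{O(n)}}$ simplices, see \cite[Chapter~5]{BPR}. Many other
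measures of the complexity of $X$ are only singly exponential in $n$. This is so
for the Betti numbers, \cite{Mi,BPR}, for partitions into smooth pieces,
\cite{GV}, for simplicial models of the homotopy type in a fixed range of
degrees, \cite{BK}, and for the number of homotopy types in a family,
\cite{BV}. Whether $X$ always has a triangulation, or a stratification, of
singly exponential size is one of the main open questions in quantitative real
algebraic geometry, see, e.g., \cite{B,BK}. In this paper we answer it in the
negative.

Let us first say what we mean by a \emph{stratification} of $X$. It is a
partition into finitely many connected topological manifolds, the strata, such
that the closure of each stratum is a union of strata. The strata need not be
semialgebraic or smooth. The open simplices of any triangulation form a
stratification, and so do the cells of a regular cell complex and the connected
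strata of a Whitney stratification.

Our construction resembles the calculus for Vogel cycles of Andersson, Samuelsson
Kalm, Wulcan, and Yger, \cite{ASWY}. They build these cycles by iterating an
operator $[Y]\mapsto[H]\w[Y]$, which discards the components of $Y$ that lie in
the divisor $H$ and intersects the others with $H$. Their generalized King
formula identifies the fixed part of the outcome with the distinguished
varieties, which are the images of the components of an exceptional divisor. Two
features of this picture have counterparts here. On supports the operator is
\begin{equation}\label{wedge}
H\w Y=H\cap\overline{Y\setminus H},
\end{equation}
so every stratification has to respect it. On the other hand, its outcome is an
image under a blow-down, and we will see that any proper projection arises in
this way. A stratification of a suitable set is therefore forced to carry out a
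long sequence of eliminations.

We can now state the main theorem.

\begin{thm}\label{main}
Let $n\ge10$, $d\ge2$, $m\ge1$, and put $r=\lfloor(n-6)/4\rfloor$. There is a
compact contractible semialgebraic set $X\subset\R^n$, described by at most
$2m+2n$ polynomials of degree at most $d$ with integer coefficients, such that
every stratification of $X$ has at least
$$
(md)^{2^r}
$$
strata of dimension zero. In particular, every simplicial complex homeomorphic
to $X$ has at least this many vertices.
\end{thm}

For $m\ge n$ and $s=2m+2n$ the lower bound is at least $(sd/4)^{2^r}$, so it
matches the upper bound in all three parameters, apart from the constant in the
top exponent. For $m=1$ and $d=2$ the coefficients are $O(n)$. Hence no
algorithm can list the simplices of a triangulation in less than doubly
exponential time.

Doubly exponential lower bounds are known for quantifier elimination and for
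\emph{cylindrical} decompositions, by Davenport--Heintz, \cite{DH},
Weispfenning, \cite{W}, and Brown--Davenport, \cite{BD}. We borrow from these
works the device of composing a map with itself while using only one copy of
its graph. Their bounds depend on the compatibility of the decomposition with
prescribed projections, and a triangulation is subject to no such condition. We
are not aware of an earlier lower bound for triangulations or stratifications
that is more than singly exponential.

Basu and Vorobjov, \cite{BV}, asked whether their singly exponential bound on
the number of homotopy types in a family extends to homeomorphism types. It
does not.

\begin{thm}\label{family}
With $n,d,m,r$ as above, there is a semialgebraic subset of $\R^n\times\R$,
described by at most $2m+2n+1$ polynomials of degree at most $d$, whose fibers
$X_\lambda$, $\lambda\in\R$, are compact and contractible and fall into at
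least $(md)^{2^r}/(3r+3)!$ homeomorphism types.
\end{thm}

The inequalities in the description of $X$ are not essential, and neither is
the real field.

\begin{thm}\label{quartic}
Let $r\ge1$.

\noindent\emph{(i)} There is a real polynomial of degree $4$ in $16r+19$
variables whose real zero set is compact and has at least $2^{2^r}$ strata of
dimension zero in every stratification.

\noindent\emph{(ii)} There is a reduced quartic hypersurface in $\C^{28r+29}$
that has at least $2^{2^r}$ strata of dimension zero in every complex algebraic
Whitney stratification.
\end{thm}

Doubly exponential upper bounds for computing canonical Whitney stratifications
were given by Mostowski--Rannou, \cite{MR}, and Rannou, \cite{Ra}.

The growth in these theorems comes from intersecting the outcomes of two
different products. A single chain of products obeys B\'ezout's inequality, and
one chain is enough to control homology. This leads to our last result.

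\begin{thm}\label{bezout}
Let $Q_1,\ldots,Q_\ell$ be real polynomials in $n$ variables with
$\deg Q_i\le d_i$, where $1\le d_1\le\cdots\le d_\ell$. Assume that
$V_i=\{Q_1=\cdots=Q_i=0\}\subset\R^n$ has real dimension at most $k_i$, where
$n=k_0\ge k_1\ge\cdots\ge k_\ell\ge0$. Then the sum of the Betti numbers of
$V_\ell$, over any field, is at most
$$
(2\ell+2)^n\,d_1^{k_0-k_1}\cdots d_{\ell-1}^{k_{\ell-2}-k_{\ell-1}}\,
d_\ell^{k_{\ell-1}}.
$$
\end{thm}

Barone and Basu, \cite{BB}, proved a bound of this form for the number of
connected components, with the constant $O(n)^{2n}$ and for $\ell\le n$ and
well separated degrees; see also \cite{Wa}. The extension to the higher Betti
numbers was left open, cf.\ \cite{BR}.

\begin{remark}
The sets in Theorems~\ref{main}--\ref{quartic} are very singular. Our method
says nothing about the size of triangulations of nonsingular varieties. We also
do not determine the best constant in the top exponent.
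\end{remark}

In Section~\ref{elim} we show that the product with a divisor computes
projections, and in Section~\ref{products} we iterate this.
Theorem~\ref{main} is proved in Section~\ref{proofmain}, and
Theorems~\ref{family} and~\ref{quartic} in Sections~\ref{types}
and~\ref{algebraic}. Section~\ref{betti} contains the proof of
Theorem~\ref{bezout}, and Section~\ref{examples} some examples.

\section{Preliminaries}\label{prelim}

We write $\K$ for $\R$ or $\C$. Closures are taken in the Euclidean topology.

\subsection{Saturated sets}
Let $X$ be a semialgebraic set with a stratification. We call a subset
\emph{saturated} if it is a union of strata. Let $X^{\rm top}$ be the set of
points all of whose neighborhoods in $X$ have the same topological dimension as
$X$. It depends only on the topology of $X$.

\begin{lma}\label{saturated}
\emph{(i)} Unions, intersections, differences, and closures of saturated sets
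are saturated.

\noindent\emph{(ii)} A relatively open and closed subset of a saturated set is
saturated.

\noindent\emph{(iii)} $X^{\rm top}$ is saturated.

\noindent\emph{(iv)} Every point of a finite saturated set is a stratum.
\end{lma}

\begin{proof}
Part (i) holds since there are finitely many strata and their closures are
saturated. Parts (ii) and (iv) hold since the strata are connected. An open set
$U\subset X$ meets each stratum in a countable union of compact sets. By the
sum theorem for dimension, \cite[Chapter~III]{HW}, $\dim U$ is therefore the
largest dimension of a stratum that meets $U$. Thus $X^{\rm top}$ is the
closure of the union of the strata of maximal dimension, which proves (iii).
\end{proof}

The same argument, applied to a cell decomposition, shows that the topological
dimension of a semialgebraic set is its usual real dimension.

\subsection{Products with a divisor}\label{divisor}
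Let $Y$ be an effective analytic cycle and $h$ a holomorphic function. By
\cite[Section~3]{ASWY}, $[h]\w[Y]$ is the Lelong current of the proper
intersection of the divisor of $h$ with those components of $Y$ on which $h$
does not vanish identically. We identify cycles with their currents. The
support of the product is given by \eqref{wedge}, with $H=\{h=0\}$. We take
\eqref{wedge} as the definition of $H\w Y$ for arbitrary subsets of a
topological space. By Lemma~\ref{saturated}, $H\w Y$ is saturated whenever $H$
and $Y$ are.

In Section~\ref{betti} we need the principle of conservation of number, see
\cite[\S12]{Ch} or \cite[Chapter~11]{F}. Let $Y$ be an effective cycle of pure
dimension in $\C_t\times\C^N$ with no component in a hyperplane
$t={\rm const}$. Let $Y_t$ be its fibers, so that $Y_0=[t]\w[Y]$. If an affine
subspace of dimension $N-\dim Y_0$ meets $Y_0$ at an isolated point with
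multiplicity $\nu$, then for small $t$ it meets $Y_t$ near this point in $\nu$
points, counted with multiplicity.

\section{Eliminating variables by a product with a divisor}\label{elim}

Let $W\subset\K^l$ be open and let $\pi\colon\K^k\times W\to W$ be the
projection. For $B\subset\K^k\times W$ put
$$
\widetilde B=\{(t,tx,w):\ t\neq0,\ (x,w)\in B\}
\subset\K_t\times\K^k_y\times W,
$$
and let $D=\{t=0\}$.

\begin{lma}\label{projection}
Assume that $\pi$ is proper on $B$. Then
\begin{equation}\label{projformula}
D\w\widetilde B=\{(0,0)\}\times\pi(B).
\end{equation}
If moreover $\K=\C$ and $B$ is an irreducible analytic variety, then the
closure $Y$ of $\widetilde B$ is a variety, the set \eqref{projformula} is the
only distinguished variety of the ideal $(t,y)$ on $Y$, and
$[t]\w[Y]=\pi_*[B]$.
\end{lma}

\begin{proof}
The map $\rho(t,x,w)=(t,tx,w)$ is proper on $\K\times B$, so its image is
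closed. Since $\widetilde B$ is dense in this image, the closure of
$\widetilde B$ is $\rho(\K\times B)$. Its part in $D$ is
$\rho(\{0\}\times B)$, which gives \eqref{projformula}.

In the analytic case $\rho\colon\C\times B\to Y$ is finite, is injective where
$t\ne0$, and pulls the ideal $(t,y)$ back to $(t)$. Hence the normalization of
$\C\times B$ is the normalized blow-up of this ideal. The exceptional divisor
is irreducible and lies over $\{0\}\times B$. The last formula follows from the
projection formula.
\end{proof}

The lemma applies in particular when $B$ is the graph of a continuous map from
a closed subset of $W$ to $\K^k$. Notice that $\widetilde B$ is described
without quantifiers as soon as $B$ is; one substitutes $y/t$ for $x$.

\section{Iterated products}\label{products}

Fix $r\ge1$ and put $q=3r+3$. Suppose that we are given $q$ closed subsets
\begin{equation}\label{list}
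Z,\qquad D_0,\ldots,D_r,\qquad H_0^\pm,\ldots,H_{r-1}^\pm,\qquad L
\end{equation}
of a topological space. Let $Y_0=Z\setminus(D_0\cup\cdots\cup D_r)$ and, for
$0\le i<r$,
\begin{equation}\label{recursion}
Y_{i+1}=\Big(\big(D_i\w(Y_i\cap H_i^+)\big)\cap
\big(D_i\w(Y_i\cap H_i^-)\big)\Big)\setminus(D_{i+1}\cup\cdots\cup D_r).
\end{equation}
We call $E=Y_r\cap L$ the \emph{output} of the list \eqref{list}. It is
saturated if the sets in the list are. It is preserved by homeomorphisms, and
it can be computed in any closed subspace that contains the sets in the list.

\begin{lma}\label{pullback}
Let $p\colon M\to M'$ be continuous, let $E$ be the output of a list in $M'$,
and assume that $p$ is a local homeomorphism at each point of an open set that
contains $p^{-1}(E)$. Then the list of preimages has output $p^{-1}(E)$.
\end{lma}

\begin{proof}
Preimages commute with Boolean operations. Moreover
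$\overline{p^{-1}(Y)}\subset p^{-1}(\overline Y)$, with equality on the given
open set $U$. The only sets that are subtracted in the recursion are the $D_j$.
By induction, the $i$th set built from the preimages is therefore contained in
$p^{-1}(Y_i)$ and agrees with it on $U$. The same then holds for the outputs,
and $p^{-1}(E)\subset U$.
\end{proof}

We now choose a list in $\K^{4r+4}$. Let $I\subset\K$ be closed, let
$\phi\colon I\to I$ be continuous, and let $\phi_i$ be the $2^i$-fold iterate
of $\phi$. Thus $\phi_0=\phi$ and $\phi_{i+1}=\phi_i\circ\phi_i$. Put
$$
g_0(\alpha)=(\alpha,\phi_0(\alpha),0),\qquad
g_i(\alpha)=(\alpha,\phi_i(\alpha),\phi_{i-1}(\alpha)),\quad i\ge1,
$$
and $G_i=g_i(I)$. We write the points of $\K^{4r+4}$ as $w=(w_0,\ldots,w_r)$
with $w_i=(t_i,a_i,b_i,c_i)$, and where $t_i\ne0$ we put
$$
x_i=(\alpha_i,\beta_i,\gamma_i)=(a_i,b_i,c_i)/t_i.
$$
Let
\begin{align*}
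D_i&=\{t_i=0\},\\
H_i^+&=\{a_it_{i+1}=a_{i+1}t_i,\ \ b_it_{i+1}=c_{i+1}t_i\},\\
H_i^-&=\{a_it_{i+1}=c_{i+1}t_i,\ \ b_it_{i+1}=b_{i+1}t_i\},\\
L&=\{t_r=1,\ b_r=0\},
\end{align*}
and let $Z$ be any closed set such that
$Z\setminus D_0=\{t_0\ne0,\ x_0\in G_0\}$.

\begin{prop}\label{output}
For this list and $0\le i\le r$,
\begin{equation}\label{Yi}
Y_i=\{w:\ w_0=\cdots=w_{i-1}=0,\ \ t_i\cdots t_r\ne0,\ \ x_i\in G_i\}.
\end{equation}
Hence the output is
$E=\{(0,\ldots,0,(1,g_r(\alpha))):\ \alpha\in I,\ \phi_r(\alpha)=0\}$.
\end{prop}

\begin{proof}
For $i=0$ this is the choice of $Z$. Assume \eqref{Yi} for some $i<r$, and let
$W$ be the open set of all $(w_{i+1},\ldots,w_r)$ with
$t_{i+1}\cdots t_r\ne0$. On $Y_i$ the equations of $H_i^+$ say that
$\alpha_i=\alpha_{i+1}$ and $\beta_i=\gamma_{i+1}$, and those of $H_i^-$ say
that $\alpha_i=\gamma_{i+1}$ and $\beta_i=\beta_{i+1}$. Consider the closed
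subsets
$$
A^+=\{\alpha_{i+1}\in I,\ \gamma_{i+1}=\phi_i(\alpha_{i+1})\},\qquad
A^-=\{\gamma_{i+1}\in I,\ \beta_{i+1}=\phi_i(\gamma_{i+1})\}
$$
of $W$. Let $B^+$ be the graph of $g_i(\alpha_{i+1})$ over $A^+$, and $B^-$ the
graph of $g_i(\gamma_{i+1})$ over $A^-$. Then
$$
Y_i\cap H_i^\pm=\{0\}\times\widetilde{B^\pm},
$$
where the first factor stands for $w_0,\ldots,w_{i-1}$ and $t_i$ plays the role
of $t$. By Lemma~\ref{projection}, the part of $D_i\w(Y_i\cap H_i^\pm)$ outside
$D_{i+1}\cup\cdots\cup D_r$ is
$\{w_0=\cdots=w_i=0\}\times A^\pm$. Finally, $A^+\cap A^-$ is the set where
$\alpha_{i+1}\in I$, $\gamma_{i+1}=\phi_i(\alpha_{i+1})$, and
$\beta_{i+1}=\phi_{i+1}(\alpha_{i+1})$, that is, where $x_{i+1}\in G_{i+1}$.
\end{proof}

\section{Proof of the lower bound (Theorem~\ref{main})}\label{proofmain}

Proposition~\ref{output} already gives a lower bound for stratifications that
are compatible with a prescribed family of sets. We first encode such a family
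in the topology of a single set.

Let $M$ be a semialgebraic set of pure dimension, and let $A_1,\ldots,A_q$ be
closed semialgebraic subsets of smaller dimension. Let $C_0,\ldots,C_q$ be
closed semialgebraic sets in a Euclidean space, all of the same pure positive
dimension, such that any two of them meet exactly in the origin $o$. Put
\begin{equation}\label{book}
X=(M\times C_0)\cup(A_1\times C_1)\cup\cdots\cup(A_q\times C_q),
\end{equation}
and call $A_j\times(C_j\setminus\{o\})$, $j\ge1$, the \emph{pages} of $X$.

\begin{lma}\label{pages}
We have $X^{\rm top}=M\times C_0$. The complement is the disjoint union of the
pages, each of which is open and closed in it, and the closure of the $j$th
page meets $X^{\rm top}$ in $A_j\times\{o\}$. In particular, the sets
$A_j\times\{o\}$ are saturated for every stratification of $X$.
\end{lma}

\begin{proof}
The closed set $M\times C_0$ has pure dimension, and its complement is the
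union of the pages, which have smaller dimension. This gives the first
statement. The closure of the $j$th page is $A_j\times C_j$, since $o$ is not
isolated in $C_j$. It misses the other pages and meets $M\times C_0$ in
$A_j\times\{o\}$. The last statement now follows from Lemma~\ref{saturated}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $I=[-1,1]$, let $T_d$ be the Chebyshev polynomial of degree $d$, and put
$s_j=-1+2j/m$. For $j=1,\ldots,m$ let
$$
\psi_j(\alpha)=T_d\big((-1)^j(m\alpha+m+1-2j)\big),
$$
and let $\phi=\psi_j$ on $[s_{j-1},s_j]$. Then $\phi\colon I\to I$ is
continuous, and $I$ is the union of $md$ consecutive intervals, each of which
is mapped bijectively onto $I$. Every point of $(-1,1)$ thus has exactly $md$
preimages, all in $(-1,1)$. Hence $\phi_r$ has exactly
$$
N=(md)^{2^r}
$$
zeros. We take
$$
Z=\bigcup_{j=1}^m\big\{c_0=0,\ \ t_0^{d-1}b_0=t_0^d\,\psi_j(a_0/t_0),\ \
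s_{j-1}t_0^2\le a_0t_0\le s_jt_0^2\big\},
$$
where $t_0^d\psi_j(a_0/t_0)$ is read as a homogeneous polynomial. By
Proposition~\ref{output}, the output $E$ of the list in Section~\ref{products}
consists of $N$ points. They have norm at most $\sqrt3$.

Let $M\subset\R^{4r+4}$ be the closed ball of radius $2$ about the origin, and
let $A_1,\ldots,A_q$ be the intersections of the sets in the list with $M$.
Each of them lies in a proper algebraic subset. Let
$C_j=\{(\sigma,j\sigma):0\le\sigma\le1\}\subset\R^2$, and define
$X\subset\R^{4r+6}$ by \eqref{book}. This set is compact, and it deformation
retracts onto $M\times\{o\}$.

Consider any stratification of $X$. By Lemma~\ref{pages} the sets
$A_j\times\{o\}$ are saturated, and hence so is their output. By
Lemma~\ref{pullback}, applied to the inclusion of $M$ in $\R^{4r+4}$, this
output is $E\times\{o\}$. By Lemma~\ref{saturated}(iv), each of its $N$ points
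is a stratum.

It remains to count polynomials. We have used $2m+2$ for $Z$, $r+1$ for the
$D_i$, $4r$ for the $H_i^\pm$, two for $L$, one for $M$, and $3r+6$ for the
$C_j$. This makes $2m+8r+12$ in all. They have degree at most $d$, and integer
coefficients once denominators are cleared. Placing $X$ in $\R^n$ takes
$n-4r-6$ further linear equations, and the total is at most $2m+2n$.
\end{proof}

\section{Topological types in a family}\label{types}

\begin{proof}[Proof of Theorem~\ref{family}]
In the preceding construction replace $L$ by $L\cap\{a_r\le\lambda\}$. This
gives compact contractible sets $X_\lambda$, with lists
$A_1(\lambda),\ldots,A_q(\lambda)$. Let $\lambda_1<\cdots<\lambda_N$ be the
zeros of $\phi_r$. By Proposition~\ref{output} and Lemma~\ref{pullback}, the
output of the list for $\lambda_\nu$ has exactly $\nu$ points.

The sets $Z$, $D_i$, and $H_i^\pm$ are cones, and
$L\cap\{a_r\le\lambda_\nu\}\cap M$ is convex and nonempty. Thus every
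$A_j(\lambda_\nu)$ is connected, and the pages are precisely the connected
components of the complement of $X_{\lambda_\nu}^{\rm top}$. By
Lemma~\ref{pages}, a homeomorphism $X_{\lambda_\mu}\to X_{\lambda_\nu}$ maps
the sets $A_j(\lambda_\mu)\times\{o\}$ onto the sets
$A_j(\lambda_\nu)\times\{o\}$ in some order. It follows that $\mu$ is the
number of points in the output of some reordering of the list for
$\lambda_\nu$. For a given $\nu$ there are at most $q!$ such numbers. Each
homeomorphism class therefore contains at most $q!=(3r+3)!$ of the $N$ sets
$X_{\lambda_\nu}$.
\end{proof}

\section{Algebraic sets and Whitney stratifications}\label{algebraic}

In this section $I=\K$, $\phi(\alpha)=2\alpha^2-1$, and
$$
Z=\{c_0=0,\ b_0t_0=2a_0^2-t_0^2\}.
$$
Then $\phi_r$ is the Chebyshev polynomial of degree $2^{2^r}$, so the output
$E$ consists of $2^{2^r}$ real points of norm at most $\sqrt3$. The $j$th set
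in the list is of the form $\{P_j=P_j'=0\}$, where $P_j$ and $P_j'$ are
polynomials in $w$ of degree at most $2$. We introduce new variables
$p_j,p_j'$, $1\le j\le q$, and $u_0,\ldots,u_q$, and consider the $5q$
equations
\begin{equation}\label{quadrics}
\begin{gathered}
p_j=P_j(w),\quad p_j'=P_j'(w),\quad u_jp_j=0,\quad u_jp_j'=0,
\qquad 1\le j\le q,\\
u_j(u_{j+1}+\cdots+u_q)=0,\qquad 0\le j<q.
\end{gathered}
\end{equation}
The second line says that at most one $u_j$ is nonzero, as one sees by
considering the last two nonzero ones. The first line determines $p_j,p_j'$,
and says that $w$ lies in the $j$th set of the list if $u_j\neq0$.

\begin{proof}[Proof of Theorem~\ref{quartic}]
(i) Take $\K=\R$. Add variables $w',v_0,\ldots,v_q$ and the equations
$|w|^2+w'^2=4$ and $u_j^2+v_j^2=2u_j$. There are now $16r+19$ variables, and
the sum of the squares of all the equations is a quartic polynomial. Its zero
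set is homeomorphic to a compact set of the form \eqref{book}. Here $M$ is the
sphere $|w|^2+w'^2=4$, the $A_j$ are the preimages of the sets in the list
under $(w,w')\mapsto w$, and the $C_j$ are circles. The projection is a local
homeomorphism over the open ball of radius $2$. By Lemmas~\ref{pullback}
and~\ref{pages}, the preimage of $E$ is saturated for every stratification, and
we conclude as before.

(ii) Take $\K=\C$, write the equations \eqref{quadrics} as
$f_1=\cdots=f_{5q}=0$, and let $V$ be their solution set. It is isomorphic to a
set of the form \eqref{book}, with $M=\C^{4r+4}$ and with the coordinate axes
in $\C^{q+1}$ as the $C_j$. Hence every stratification of $V$ has at least
$2^{2^r}$ strata of dimension zero. With new variables $z_\nu$, put
$$
h=\sum_{\nu=1}^{5q}z_\nu^2\,(f_\nu+z_\nu).
$$
This is a quartic in $28r+29$ variables, and
$$
\frac{\partial h}{\partial z_\nu}=z_\nu(2f_\nu+3z_\nu),\qquad
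\frac{\partial^2h}{\partial z_\nu^2}=2f_\nu+6z_\nu.
$$
The first derivatives have a common zero set of codimension $5q>1$, so $h$ has
no repeated factor. If both displayed derivatives vanish, then
$z_\nu=f_\nu=0$. Conversely, $h$ vanishes to order at least $3$ wherever all
$z_\nu$ and $f_\nu$ vanish. Thus $V\times\{0\}$ is the set where the
hypersurface $\{h=0\}$ has multiplicity at least $3$. By Hironaka's theorem,
\cite{Hi}, the multiplicity of a reduced complex variety of pure dimension is
constant along each connected stratum of a complex analytic Whitney
stratification. Therefore $V\times\{0\}$ is a closed saturated set, and the
strata that it contains form a stratification of $V$.
\end{proof}

\section{A real B\'ezout inequality}\label{betti}

Let $\Gamma$ be an effective algebraic cycle of dimension $n$ in
$\C^n_x\times\C^n_\xi$. Let $\delta_j(\Gamma)$ be the number of its
intersection points with $j$ generic affine hyperplanes in $x$ and $n-j$
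generic affine hyperplanes in $\xi$. These are the bidegrees of its closure in
$\P^n\times\P^n$. If each component of $\Gamma$ projects onto a set of
dimension at most $k$ in $\C^n_x$, then $\delta_j(\Gamma)=0$ for $j>k$.

For a polynomial map $G\colon\C^n\to\C^n$ put $S_G(x,\xi)=(x,\xi+G(x))$. These
automorphisms commute with each other. The cycles $S_{G/t}\Gamma$, $t\ne0$, are
the fibers of a cycle whose closure in $\C_t\times\C^{2n}$ we denote by
$\widehat\Gamma$. We put
$$
\Gamma^G=[t]\w[\widehat\Gamma].
$$
When $\Gamma=\{\xi=0\}$, this is MacPherson's graph construction, \cite{F}. In
that case $\Gamma^G$ is the normal cone of the scheme $G=0$, its components lie
over the distinguished varieties, and its linear sections project to the Vogel
cycles whose mean values appear in the generalized King formula, cf.\
\cite{vG,ASWY}.

\begin{lma}\label{degrees}
If $\deg G\le e$, then $\delta_j(S_G\Gamma)$ and $\delta_j(\Gamma^G)$ are both
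at most
$$
\sum_{i\ge j}\binom{n-j}{i-j}e^{i-j}\,\delta_i(\Gamma).
$$
\end{lma}

\begin{proof}
Under $S_{G/t}$ the hyperplanes in $x$ and in $\xi$ pull back to hypersurfaces
of bidegrees at most $(1,0)$ and $(e,1)$, respectively. By B\'ezout's inequality
on $\P^n\times\P^n$, \cite[Chapter~12]{F}, the displayed sum bounds the number
of isolated points of $S_{G/t}\Gamma$ on any $j$ hyperplanes in $x$ and $n-j$
hyperplanes in $\xi$. The bound passes to $t=0$ by conservation of number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bezout}]
Let $G_i=\nabla(Q_i^2)$, which has degree less than $2d_i$. Put
$\Gamma_0=\{\xi=0\}$ and $V_0=\R^n$. Given $\Gamma_{i-1}$, we obtain $\Gamma_i$
from $\Gamma_{i-1}^{G_i}$ by discarding the components whose projection to
$\C^n_x$ has dimension larger than $k_i$. For positive integers
$\mu_1,\ldots,\mu_\ell$ and $\eta\in\R^n$ put
$$
\Psi_i=\tfrac12\sum_{\nu=1}^nx_\nu^2+\sum_{j>i}\mu_jQ_j^2,\qquad
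\Phi_i=\Psi_i-\eta\cdot x,\qquad 0\le i\le\ell.
$$
We choose $\eta$ so that the following hold for all $i$ and all choices of the
$\mu_j$.

\smallskip
\noindent(a) The cycles $S_{\nabla\Psi_i}\Gamma_i$ and
$S_{\nabla\Psi_i}\Gamma_{i-1}^{G_i}$ have finite fibers over $\xi=\eta$, with
the generic number of points, and $\eta$ is a regular value of $\nabla\Psi_0$.

\noindent(b) If $\Gamma'$ is discarded in step $i$, then
$S_{\nabla\Psi_i}\Gamma'$ contains no point $(x,\eta)$ with $x\in V_i$.
\smallskip

\noindent This excludes countably many proper subvarieties. For (b), recall
that the Zariski closure of $V_i$ has complex dimension at most $k_i$. The part
of $\Gamma'$ that lies over it is thus a proper subvariety of $\Gamma'$, and
has dimension less than $n$.

Fix $c$ so large that $V^c=V_\ell\cap\{\Phi_\ell\le c\}$ is a deformation
retract of $V_\ell$. Let $n_i$ be the number of points $(x,\eta)$ of
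$S_{\nabla\Psi_i}\Gamma_i$, counted with multiplicity, such that $x\in V_i$ and
$\Phi_i(x)\le c$. It depends only on $\mu_{i+1},\ldots,\mu_\ell$.

We claim that $n_{i-1}\le n_i$ if $\mu_i$ is large enough in terms of
$\mu_{i+1},\ldots,\mu_\ell$. Indeed, with $t=1/\mu_i$,
$$
S_{\nabla\Psi_{i-1}}\Gamma_{i-1}=S_{\nabla\Psi_i}S_{G_i/t}\Gamma_{i-1}.
$$
The points counted by $n_{i-1}$ stay in a fixed compact set and satisfy
$Q_i(x)^2=O(t)$. As $t\to0$, their accumulation points therefore lie on
$S_{\nabla\Psi_i}\Gamma_{i-1}^{G_i}$ and satisfy $x\in V_i$ and
$\Phi_i(x)\le c$. By (b) they lie on no discarded component. The claim now
follows from (a) and conservation of number.

We choose $\mu_\ell,\mu_{\ell-1},\ldots,\mu_1$ large, in this order, and get
$n_0\le n_\ell\le\delta_0(S_{\nabla\Psi_\ell}\Gamma_\ell)$. The function
$\Phi_0$ is a Morse function on $\R^n$, proper and bounded below, and $n_0$ is
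the number of its critical points in $K=\{\Phi_0\le c\}$. So the sum of the
Betti numbers of $K$ is at most $n_0$. The set $K$ contains $V^c$. If all
$\mu_j$ are large, it is contained in a neighborhood that retracts onto the
compact semialgebraic set $V^c$. Then the homology of $V^c$ injects into that
of $K$. Hence the sum of the Betti numbers of $V_\ell$ is at most
$\delta_0(S_{\nabla\Psi_\ell}\Gamma_\ell)$.

Now $\delta_n(\Gamma_0)=1$, the other bidegrees of $\Gamma_0$ vanish, and
$\nabla\Psi_\ell$ has degree $1$. Repeated use of Lemma~\ref{degrees} gives
$$
\delta_0(S_{\nabla\Psi_\ell}\Gamma_\ell)\le
\sum\frac{n!}{(j_0-j_1)!\cdots(j_{\ell-1}-j_\ell)!\,j_\ell!}\,
\prod_{i=1}^\ell(2d_i)^{j_{i-1}-j_i},
$$
where the sum is over $n=j_0\ge j_1\ge\cdots\ge j_\ell\ge0$ with $j_i\le k_i$.
Each product is at most
$$
2^nd_1^n\prod_{i=1}^{\ell-1}(d_{i+1}/d_i)^{j_i}\le
2^nd_1^{k_0-k_1}\cdots d_{\ell-1}^{k_{\ell-2}-k_{\ell-1}}d_\ell^{k_{\ell-1}},
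$$
and the multinomial coefficients add up to at most $(\ell+1)^n$.
\end{proof}

\section{Examples}\label{examples}

Our first example shows, in the simplest case, how an apparent crossing turns
into a stratum.

\begin{ex}
The lines $B^+=\{x=0,\ \alpha=0\}$ and $B^-=\{x=1,\ \beta=0\}$ in
$\R^3_{x,\alpha,\beta}$ are disjoint. So are the smooth surfaces
$$
\widetilde{B^+}=\{t\ne0,\ y=0,\ \alpha=0\},\qquad
\widetilde{B^-}=\{t\ne0,\ y=t,\ \beta=0\}
$$
in $\R^4$. Their products with $D=\{t=0\}$ are the $\beta$-axis and the
$\alpha$-axis. Hence the origin is a stratum in every stratification for which
both surfaces and $D$ are saturated. In \eqref{recursion} such crossings are
fed into the next product.
\end{ex}

\begin{ex}
For $m=1$, $d=2$, and $r=10$, Theorem~\ref{main} gives a contractible set in
$\R^{46}$, described by at most $94$ polynomials of degree at most $2$, all of
whose triangulations have at least $2^{1024}$ vertices.
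\end{ex}

The doubly exponential growth can also be seen at a single point.

\begin{ex}
In the complex setting of Section~\ref{algebraic}, the closure of $Y_r$ is the
cone in $\C^4$ over the curve $G_r$, which has degree $2^{2^r}$. This
irreducible surface is saturated, so it is the closure of one stratum. Thus
every algebraic Whitney stratification of the quartic $\{h=0\}$ has a
two-dimensional stratum whose closure has multiplicity, or Lelong number,
$2^{2^r}$ at some point. By contrast, a single chain of products with $k$
quadrics, started from the ambient space, has degree at most $2^k$.
\end{ex}

Finally we check that the exponents in Theorem~\ref{bezout} cannot be lowered,
cf.\ \cite{BB}.

\begin{ex}
Assume that the $d_i$ are even and that $n=k_0>k_1>\cdots>k_\ell=0$. Put
$$
Q_i=\sum_{k_i<\nu\le k_{i-1}}\ \prod_{j=1}^{d_i/2}(x_\nu-j)^2.
$$
Then $V_i$ has real dimension $k_i$, and $V_\ell$ consists of
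$2^{-n}\prod_id_i^{k_{i-1}-k_i}$ points.
\end{ex}

\begin{thebibliography}{99}

\bibitem{ASWY} M.~Andersson, H.~Samuelsson Kalm, E.~Wulcan, A.~Yger,
\emph{Segre numbers, a generalized King formula, and local intersections},
J. Reine Angew. Math. \textbf{728} (2017), 105--136.

\bibitem{BB} S.~Barone, S.~Basu, \emph{On a real analog of Bezout inequality
and the number of connected components of sign conditions}, Proc. London Math.
Soc. \textbf{112} (2016), 115--145.

\bibitem{B} S.~Basu, \emph{Algorithms in real algebraic geometry: a survey},
Panor. Synth\`eses \textbf{51} (2017), 107--153.

\bibitem{BK} S.~Basu, N.~Karisani, \emph{Efficient simplicial replacement of
semialgebraic sets}, Forum Math. Sigma \textbf{11} (2023).

\bibitem{BPR} S.~Basu, R.~Pollack, M.-F.~Roy, \emph{Algorithms in real
algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BR} S.~Basu, A.~Rizzie, \emph{Multi-degree bounds on the Betti numbers
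of real varieties and semi-algebraic sets and applications}, Discrete Comput.
Geom. \textbf{59} (2018), 553--620.

\bibitem{BV} S.~Basu, N.~Vorobjov, \emph{On the number of homotopy types of
fibres of a definable map}, J. London Math. Soc. \textbf{76} (2007), 757--776.

\bibitem{BD} C.~W.~Brown, J.~H.~Davenport, \emph{The complexity of quantifier
elimination and cylindrical algebraic decomposition}, Proc. ISSAC 2007, 54--60.

\bibitem{Ch} E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{DH} J.~H.~Davenport, J.~Heintz, \emph{Real quantifier elimination is
doubly exponential}, J. Symbolic Comput. \textbf{5} (1988), 29--35.

\bibitem{F} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GV} A.~Gabrielov, N.~Vorobjov, \emph{Complexity of stratifications of
semi-Pfaffian sets}, Discrete Comput. Geom. \textbf{14} (1995), 71--91.

\bibitem{vG} L.~J.~van Gastel, \emph{Excess intersections and a correspondence
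principle}, Invent. Math. \textbf{103} (1991), 197--222.

\bibitem{Hi} H.~Hironaka, \emph{Normal cones in analytic Whitney
stratifications}, Publ. Math. IH\'ES \textbf{36} (1969), 127--138.

\bibitem{HW} W.~Hurewicz, H.~Wallman, \emph{Dimension theory}, Princeton
University Press, 1941.

\bibitem{L} S.~{\L}ojasiewicz, \emph{Triangulation of semi-analytic sets}, Ann.
Scuola Norm. Sup. Pisa \textbf{18} (1964), 449--474.

\bibitem{Mi} J.~Milnor, \emph{On the Betti numbers of real varieties}, Proc.
Amer. Math. Soc. \textbf{15} (1964), 275--280.

\bibitem{MR} T.~Mostowski, E.~Rannou, \emph{Complexity of the computation of
the canonical Whitney stratification of an algebraic set in $\C^n$}, Lecture
Notes in Comput. Sci. \textbf{539} (1991), 281--291.

\bibitem{Ra} E.~Rannou, \emph{The complexity of stratification computation},
Discrete Comput. Geom. \textbf{19} (1998), 47--78.

\bibitem{Wa} M.~N.~Walsh, \emph{The polynomial method over varieties}, Invent.
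Math. \textbf{222} (2020), 469--512.

\bibitem{W} V.~Weispfenning, \emph{The complexity of linear problems in
fields}, J. Symbolic Comput. \textbf{5} (1988), 3--27.

\end{thebibliography}

\end{document}
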